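# Expanding Rings and Failure of Soliton Resolution for the Mass Subcritical Nonlinear Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing Schrödinger equation with nonlinearity $|u|^pu$ in dimension $n\ge2$, in the whole mass subcritical range $0<p<4/n$. By solving a Cauchy problem with infinite initial time, we construct radial solutions of finite energy and finite variance whose entire mass is carried by a thin spherical shell of radius of order $t^\gamma$, with $1/2<\gamma<1$. For $p<4/(2n-1)$ we also construct shells with any prescribed asymptotic speed. These solutions contain no soliton and no radiation, free or modified. Soliton resolution, as a statement about all solutions, is therefore false for these equations, even for radial data that are small in $H^1$.

MS Classification: Primary 35Q55. Secondary 35B40, 35P25.

Key words: Soliton resolution, asymptotic completeness, ring solutions.

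## 1 Introduction

The subject of this paper is the large time behaviour of solutions of the focusing nonlinear Schrödinger equation

$$i\partial_tu=-\tfrac12\Delta u-f(u),\qquad f(u)=|u|^pu. \tag{1.1}$$

Here $u$ is a complex function on $\mathbb R^{n+1}$, and we assume throughout that $n\ge2$ and $0<p<4/n$. The Cauchy problem is globally well posed in $L^2$, in $H^1$ and in $\Sigma=\{u\in H^1:xu\in L^2\}$ [4, 23]. The mass and the energy

$$M(u)=\|u\|_2^2,\qquad E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac2{p+2}\|u\|_{p+2}^{p+2}$$

are conserved. As in [8], the classification of solutions by their asymptotic behaviour splits into two questions.

**Problem 1.** Given a candidate asymptotic motion $u_a$, construct a solution $u$ with $u(t)-u_a(t)\to0$ as $t\to\infty$.

**Problem 2.** Show that a given list of asymptotic motions accounts for all solutions.

Two kinds of motion are classical for (1.1). The first is radiation, which is a free wave for $p>2/n$ and needs a phase correction for $p\le2/n$. See [4, 15], and [16, 17] for recent work on the long range case. The second is a sum of solitons [12]. The soliton resolution conjecture is Problem 2 for this list. It predicts that

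$$u(t)=\text{solitons}+\text{radiation}+o(1). \tag{1.2}$$

The conjecture is formulated sometimes for all solutions with bounded norm and sometimes for generic ones; see [18, 22] and, for the mass subcritical case, [5].

The version for all solutions is a theorem for the radial energy critical wave equation [6, 10], and for the equivariant self-dual Chern–Simons–Schrödinger equation with weighted data [11]. For the integrable equation $n=1$, $p=2$, a resolution is known for generic weighted data [2]. For mass supercritical and energy subcritical powers in high dimension, Tao [21] proved that a bounded radial solution is a free wave plus a part that approaches a compact set. The work of Soffer and collaborators, reviewed in [19], allows a weakly localized part which may spread. The spreading examples of [20] are driven by time dependent potentials. In the mass subcritical range, Masaki [13] found a minimal non-scattering solution which is not the ground state. To our knowledge, for (1.1) in this range, (1.2) has been neither proved nor disproved for any $n\geq 2$ and $p$.

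We disprove (1.2), as a statement about all solutions, for every $n\ge2$ and every $0<p<4/n$. To do so we solve Problem 1 for a third kind of motion: an expanding spherical shell whose cross section is a one dimensional soliton. The shell becomes wider and lower as it expands, so that no soliton of (1.1) remains. It stays too thin, however, to turn into radiation. Our solutions are special, and we make no claim about the generic version of the conjecture.

Our change of variables is adapted from the work of Ginibre and Velo on the modified Schrödinger map [8]. There one passes to pseudoconformal variables and writes the solution as an amplitude times a phase. The phase is given an equation of its own, which removes the large scale part of the interaction. The resulting auxiliary system is solved from infinity by an energy estimate for the linearized equation, followed by a contraction. Our proof has a similar outline, with the dilation factor as an additional unknown, which amounts to a lens transformation [3]. The small scale part of the interaction is a perturbation in [8], whereas here it holds the shell together.

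The closest earlier results concern blow up in the mass supercritical range. Collapsing rings were predicted by Fibich, Gavish and Wang [7], and constructed by Merle, Raphaël and Szeftel [14] and by Holmer, Perelman and Roudenko [9]. We borrow from those works the one dimensional profile, the scaling laws, and the use of an expansion to high order before integrating backwards in time. Our rings of zero energy are the counterparts of theirs on the other side of $p=4/n$, where a ring becomes thin at infinity instead of at the origin. Stationary solutions concentrated on spheres appear in [1]. In linear three-body scattering, additional channels were discovered by Yafaev [25].

Section 2 derives the auxiliary system and ends with the main results, Propositions 2.1 and 2.2. Section 3 contains preliminary material. The asymptotic motion is constructed in Section 4, and the Cauchy problem at infinity is solved in Section 5.

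## 2 Heuristics and formal computations

For real functions $R(t)>0$ and $\theta(t)$ we define the unitary operator

$$(\mathcal T(t)v)(x)=R^{-n/2}e^{i\varphi}\,v(x/R),\qquad \varphi=\frac{\dot R|x|^2}{2R}+\theta. \tag{2.1}$$

With $\xi=x/R$, the substitution $u=\mathcal Tv$ turns (1.1) into

$$i\partial_tv=-\frac1{2R^2}\Delta v+\Big(\dot\theta+\tfrac12R\ddot R|\xi|^2\Big)v-R^{-np/2}f(v). \tag{2.2}$$

For $R=t$ this is the pseudoconformal inversion, up to conjugation and the change $t\to1/t$.

We look for an amplitude $v$ of mass of order one, concentrated within a distance $h$ of the unit sphere. Dispersion and nonlinearity balance if $(Rh)^{-2}=R^{-np/2}h^{-p/2}$. We therefore set

$$\kappa=\frac{(n-1)p}{4-p}\in(0,1),\qquad w=R^\kappa,\qquad h=\frac wR,\qquad b=\frac{w^2\dot R}R. \tag{2.3}$$

Thus $w$ is the thickness of the shell in the variable $x$. The parameter $b$ compares the internal time scale $w^2$ with the time scale $R/\dot R$ of the expansion. Both $h$ and $b$ will tend to zero.

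We are free to impose equations on $R$ and $\theta$. We take

$$\ddot R=-\frac{A(b,h)}{Rw^2},\qquad \dot\theta=\frac{\omega(b,h)+A(b,h)/2}{w^2}, \tag{2.4}$$

with smooth real functions $A$ and $\omega$ to be chosen. Then (2.2) becomes

$$iw^2\partial_tv=-\tfrac12h^2\Delta v+\Big(\omega-\tfrac12A(|\xi|^2-1)\Big)v-h^{p/2}f(v). \tag{2.5}$$

Equations (2.4) and (2.5) form the auxiliary system. The role of $A$ and $\omega$ is to cancel the mean force and the mean frequency which the shell induces on itself.

We next put

$$y=\frac{|\xi|-1}h=\frac{|x|-R}w,\qquad v=h^{-1/2}V,\qquad\alpha=hA.$$

Since $R^{-n/2}h^{-1/2}=w^{-2/p}$, we have $u=w^{-2/p}e^{i\varphi}V$. For any function of that form,

$$i\partial_tu+\tfrac12\Delta u+f(u)=w^{-2-2/p}e^{i\varphi}\,\mathcal E, \tag{2.6}$$

where primes denote derivatives in $y$ and

$$\begin{aligned}\mathcal E={}&iDV+i(1-\kappa)b\big(yV'+\tfrac12V\big)+\tfrac12V''+\frac{(n-1)h}{2(1+hy)}V'\\&-\omega V+\alpha\big(y+\tfrac12hy^2\big)V+f(V).\end{aligned} \tag{2.7}$$

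Here $D=w^2\partial_t$ at fixed $y$. By (2.3) and (2.4), it acts on functions of $(b,h)$ as

$$D=(\kappa-1)bh\,\partial_h+\big((2\kappa-1)b^2-\alpha h\big)\partial_b. \tag{2.8}$$

For $b=h=0$ and $\omega=1/2$, the equation $\mathcal E=0$ is solved by the one dimensional soliton

$$Q(y)=\Big(\frac{p+2}4\Big)^{1/p}\cosh^{-2/p}(py/2),\qquad -\tfrac12Q''+\tfrac12Q=Q^{p+1}.$$

Solvability at first order will give

$$A(0,0)=A_0:=\frac{(n-1)p}{p+4}. \tag{2.9}$$

The radius then moves approximately in the potential $-(A_0/2\kappa)R^{-2\kappa}$, and it can escape with any asymptotic speed $c\ge0$. For $c=0$ it grows like $t^\gamma$, where

$$\gamma=\frac1{1+\kappa}=\frac{4-p}{4+(n-2)p}\in(1/2,1).$$

The approximation is consistent if $b\to0$, that is if $w\ll t^{1/2}$. This is the scale at which the interaction is split in [8], expressed in the original variables. The condition always holds for $c=0$. For $c>0$ it requires $\kappa<1/2$, or equivalently $p<4/(2n-1)$.

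We now state the results. Let $\sigma_n$ be the area of the unit sphere of $\mathbb R^n$.

**Proposition 2.1.** *Let $n\ge2$ and $0<p<4/n$. Let $c=0$, or let $c>0$ and $p<4/(2n-1)$. Then there exist smooth real functions $R$ and $\theta$, defined for large $t$, and a radial solution $u\in\mathcal C(\mathbb R,\Sigma)$ of (1.1) such that*

$$\Big\|u(t)-w^{-2/p}e^{i\varphi}\,Q\Big(\frac{|x|-R}w\Big)\Big\|_{H^1}\le C\,\frac{w^2}t\longrightarrow0\quad\text{as }t\to\infty, \tag{2.10}$$

*with $\varphi$ and $w$ defined by (2.1) and (2.3). The radius satisfies*

$$R\sim\Big((1+\kappa)\sqrt{\tfrac{4-p}{4+p}}\;t\Big)^\gamma\ \ \text{if }c=0,\qquad R\sim ct\ \ \text{if }c>0. \tag{2.11}$$

*Furthermore $M(u)=\sigma_n\|Q\|_2^2$ and $E(u)=c^2M(u)/2$.*

To exclude every usual reading of (1.2), we use two broad definitions. Let $z(t)$, $t\ge1$, be a bounded family in $L^2$.

* It is *localized* if, for some points $x(t)$, the functions $|z(t,x(t)+\cdot)|$ form a precompact subset of $L^2$. This covers ground states, excited states and breathers, with arbitrary trajectories and phases.
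* It is *radiative* if at least one of the two families of densities $|\widehat z(t,\cdot)|^2$ and $t^n|z(t,t\,\cdot)|^2$ is uniformly integrable. By this we mean that the integral over a set tends to zero with the measure of the set, uniformly in $t$. This covers free waves, and free waves modified by any real phase in momentum or in position, since one of the two densities is then independent of $t$.

**Proposition 2.2.** *Let $n\ge2$ and $0<p<4/n$.*

*(1) Let $u$ be a solution obtained in Proposition 2.1. Then $\int u(t)\overline{z(t)}\,dx\to0$ for every localized or radiative family $z$. In particular $u(t)$ is not a finite sum of such families up to an error tending to zero in $L^2$.*

*(2) Radial solutions in $\mathcal C(\mathbb R,\Sigma)$ with that property exist with any positive mass and zero energy, and with arbitrarily small $H^1$ norm. If $p<4/(2n-1)$, they exist with any positive mass and any positive energy.*

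**Remark 2.1.** Since $4/(2n-1)>2/n$, both kinds of ring occur for short range as well as for long range powers. In all cases the potential $|u|^p$ on the shell has size $w^{-2}$, which is not integrable in time.

The technical part is arranged as follows. In Section 4 we solve $\mathcal E=0$ as a formal series (Proposition 4.1) and sum the series (Proposition 4.2). In Section 5 we prove a polynomial bound for the linearized evolution (Proposition 5.1), solve the nonlinear problem (Proposition 5.2), and deduce the two results above.

## 3 Notation and preliminary estimates

All functions on $\mathbb R^n$ are radial from now on. We regard $L^2$ as a real Hilbert space, with $\langle g_1,g_2\rangle=\operatorname{Re}\int\overline g_1g_2$. The derivative $f'(z)$ is a symmetric real linear map of $\mathbb C$. It is homogeneous of degree $p$ and satisfies

$$f'(e^{i\phi}z)=e^{i\phi}f'(z)e^{-i\phi},\qquad f'(z)\,iz=if(z).$$

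A quantity is *negligible* if it is $O(t^{-m})$ for every $m$ as $t\to\infty$. We fix an even function $\chi\in\mathcal C_0^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

Let $r=p+2$ and $q=4r/(np)$, so that $q>r$. For $I_j=[j,j+1]$ we set

$$X_j=\mathcal C(I_j,L^2)\cap L^q(I_j,L^r),\qquad X_j'=L^1(I_j,L^2)+L^{q'}(I_j,L^{r'}).$$

We use the following standard facts [4, 23].

**Lemma 3.1.** *(1) If $i\partial_t\varepsilon+\frac12\Delta\varepsilon=G$ in $I_j$, then $\|\varepsilon\|_{X_j}\le C(\|\varepsilon(j+1)\|_2+\|G\|_{X_j'})$.*

*(2) Equation (1.1) has a global solution for all data in $L^2$. The solution is unique in $\mathcal C(I,L^2)\cap L^q(I,L^r)$ on any compact interval $I$, and its mass is conserved. If it belongs to $H^1$ (resp. $\Sigma$) at one time, it belongs to $\mathcal C(\mathbb R,H^1)$ (resp. $\mathcal C(\mathbb R,\Sigma)$) and its energy is conserved. Its $H^1$ norm is then bounded in terms of $M$ and $E$.*

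We turn to the one dimensional soliton. Integrating the equation for $Q$ against $Q$ and $yQ'$ gives

$$\|Q'\|_2^2=\frac p{p+4}\|Q\|_2^2. \tag{3.1}$$

Let $L=-\frac12\partial_y^2+\frac12-f'(Q)$. It acts on real and imaginary parts as

$$L_+=-\tfrac12\partial_y^2+\tfrac12-(p+1)Q^p,\qquad L_-=-\tfrac12\partial_y^2+\tfrac12-Q^p.$$

By scaling, the even function $Q_1=(2/p)Q+yQ'$ satisfies

$$LQ_1=-Q,\qquad\langle Q_1,Q\rangle=(2/p-1/2)\|Q\|_2^2>0. \tag{3.2}$$

Let $\mathcal P$ be the algebra of smooth complex functions on $\mathbb R$ each of whose derivatives is polynomially bounded. Then $Q\mathcal P$ is the space of smooth functions each of whose derivatives is bounded by a polynomial times $e^{-|y|}$.

**Lemma 3.2.** *(1) The kernel of $L$ is spanned by $iQ$ and $Q'$. There are $c_0,C>0$ such that for all $\psi\in H^1(\mathbb R)$*

$$\langle\psi,L\psi\rangle\ge c_0\|\psi\|_{H^1}^2-C\big(\langle\psi,Q\rangle^2+\langle\psi,iQ\rangle^2+\langle\psi,Q'\rangle^2\big). \tag{3.3}$$

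*(2) If $\Phi\in Q\mathcal P$ is orthogonal to $\ker L$, there is a unique $V\in Q\mathcal P$ orthogonal to $\ker L$ with $LV=\Phi$. If $\Phi$ is even, so is $V$.*

**Proof.** Part (1) is due to Weinstein [24]. It follows from Sturm's theorem and (3.2): $Q$ is the ground state of $L_-$, and $Q'$ is the second eigenfunction of $L_+$.

For Part (2), the essential spectrum of $L_\pm$ is $[1/2,\infty)$. Hence there is a unique solution in $H^2$ orthogonal to the kernel, and uniqueness gives the statement on parity. That solution is bounded and satisfies

$$V=e^{-|\cdot|}*\big(\Phi+f'(Q)V\big).$$

Since $|f'(Q)|\le Ce^{-p|y|}$, finitely many iterations bound $V$ by a polynomial times $e^{-|y|}$. The same formula bounds $V'$, and the equation bounds the higher derivatives. ∎

We finally solve the equation for the radius. Define

$$\tau=t\dot R/R,\qquad s=h/b=1/(w\dot R),\qquad\text{so that}\quad b=\tau w^2/t. \tag{3.4}$$

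**Lemma 3.3.** *Let $A$ be smooth near the origin and satisfy (2.9). Let $c$ be as in Proposition 2.1. Then the first equation in (2.4) has an increasing solution on $[1,\infty)$ which satisfies (2.11) and $\dot R\to c$. Moreover $\tau$ has a positive limit, $s$ is bounded, and $b$ and $h$ are comparable to negative powers of $t$. For every $j$,*

$$|(t\partial_t)^jb|+|(t\partial_t)^jh|\le C_jb,\qquad|(t\partial_t)^j\tau|+|(t\partial_t)^js|\le C_j. \tag{3.5}$$

**Proof.** We look for a solution with $\dot R^2=c^2+R^{-2\kappa}\zeta(R)$. It suffices to solve

$$\zeta(R)=2R^{2\kappa}\int_R^\infty A\Big(\big(c^2\lambda^{4\kappa-2}+\lambda^{2\kappa-2}\zeta(\lambda)\big)^{1/2},\lambda^{\kappa-1}\Big)\lambda^{-1-2\kappa}\,d\lambda.$$

Consider continuous functions on $[R_0,\infty)$ with $|\zeta-A_0/\kappa|\le A_0/2\kappa$. Both arguments of $A$ tend to zero uniformly as $\lambda\to\infty$. The derivative of the first argument with respect to $\zeta$ is $O(\lambda^{\kappa-1})$. For large $R_0$ the right hand side is therefore a contraction of that set. Its fixed point tends to $A_0/\kappa=(4-p)/(4+p)$.

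Integrating the first order equation for $R$ with $R(1)=R_0$ gives (2.11) and all the assertions except (3.5). That estimate follows by induction from

$$\begin{aligned}t\partial_tb&=\tau(2\kappa-1-As^2)b,&t\partial_th&=\tau(\kappa-1)h,\\ t\partial_ts&=\tau(As^2-\kappa)s,&t\partial_t\tau&=\tau-\tau^2(1+As^2).\end{aligned}$$

∎

## 4 The asymptotic motion

We first regard $b$ and $h$ as independent formal variables, and consider series

$$V=Q+\sum_{m\ge1}V_m,\qquad\omega=\tfrac12+\sum_{m\ge1}\omega_m,\qquad\alpha=\sum_{m\ge1}\alpha_m. \tag{4.1}$$

Terms with index $m$ are homogeneous polynomials of degree $m$ in $(b,h)$. The coefficients of $V_m$ lie in $Q\mathcal P$, and those of $\omega_m$ and $\alpha_m$ are real. We define $f(V)=Q^{p+1}f(V/Q)$ by the Taylor series of $f$ at the point $1$. Then (2.7) and (2.8) define a series $\mathcal E=\sum_{m\geq1}\mathcal E_m$ with coefficients in $Q\mathcal P$.

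**Proposition 4.1.** *There exist series (4.1) such that $\mathcal E=0$, $\alpha$ is divisible by $h$, and $\alpha_1=A_0h$.*

**Proof.** The operator $D$ annihilates constants and raises the degree by at least one. Hence

$$\mathcal E_m=-LV_m-\omega_mQ+\alpha_myQ+\Phi_m, \tag{4.2}$$

where $\Phi_m$ depends only on the terms of index less than $m$.

Let $J=(1+hy)^{n-1}$ and $\mathcal M=\int|V|^2J\,dy=\sum\mathcal M_m$. For any series (4.1) we have the conservation law

$$D\mathcal M=2\langle iV,J\mathcal E\rangle. \tag{4.3}$$

To check it, note that the last three terms of (2.7) do not contribute to the right hand side. Neither do the two preceding ones, whose sum is $(2J)^{-1}(JV')'$. The first term gives $\int D(|V|^2)J$. Since $yJ'=h\partial_hJ$, the second gives

$$(1-\kappa)b\int(y|V|^2)'J=(\kappa-1)b\int|V|^2h\partial_hJ=\int|V|^2DJ.$$

We now argue by induction. Suppose that the terms of index less than $m$ have been chosen so that $\mathcal E_j=0$ and $\mathcal M_j=0$ for $1\le j<m$. Then $D\mathcal M$ has no term of degree $\le m$. The terms of degree $m$ in (4.3) give $\langle iQ,\mathcal E_m\rangle=0$, and so $\langle iQ,\Phi_m\rangle=0$.

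Since $\langle yQ,Q'\rangle=-\|Q\|_2^2/2\neq0$, there is a unique $\alpha_m$ for which $\Phi_m+\alpha_myQ$ is also orthogonal to $Q'$. Lemma 3.2, applied to each coefficient, provides $\widetilde V_m$ with $L\widetilde V_m=\Phi_m+\alpha_myQ$. Set

$$V_m=\widetilde V_m+\omega_mQ_1.$$

By (3.2) and (4.2), $\mathcal E_m=0$ for any $\omega_m$. Now $\mathcal M_m$ equals $2\langle Q,V_m\rangle$ plus terms already determined. By (3.2) we can choose $\omega_m$ so that $\mathcal M_m=0$. This completes the induction.

Set $h=0$ in this construction. If the $V_j$ are then even and the $\alpha_j$ vanish for $j<m$, the function $\Phi_m$ is even. Consequently $\alpha_m$ vanishes and $V_m$ is even. Thus $\alpha$ is divisible by $h$.

Finally,

$$\Phi_1=i(1-\kappa)b\big(yQ'+\tfrac12Q\big)+\tfrac12(n-1)hQ',$$

so that $\alpha_1=(n-1)h\|Q'\|_2^2/\|Q\|_2^2=A_0h$ by (3.1). ∎

By Borel's lemma we choose smooth real functions $A(b,h)$ and $\omega(b,h)$ with Taylor series $\alpha/h$ and $\omega$. We take $R$ from Lemma 3.3 and $\theta$ from (2.4). From now on $b$ and $h$ are functions of $t$.

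Let $\ell=(\ln t)^2$. We work in the region

$$\Omega=\{(t,y):t\ge T_0,\ |y|\le4\ell\},$$

with $T_0$ so large that $h|y|\le1/2$ there. We increase $T_0$ below when necessary.

Let $\mathcal O_m$ be the class of smooth functions $g$ on $\Omega$ such that for all $j,k$ there are $C,N$ with

$$|(t\partial_t)^j\partial_y^kg|\le Cb^m(1+|y|)^N.$$

We use the same notation for restrictions to $|y|\le2\ell$. We have $\mathcal O_m\mathcal O_{m'}\subset\mathcal O_{m+m'}$. By (3.4) and (3.5), $D\mathcal O_m\subset\mathcal O_{m+1}$ and $g_m:=V_m/Q\in\mathcal O_m$.

Since $b$ decays like a power of $t$, each derivative of $g_m$ is $o(b^{m-1})$ uniformly in $|y|\le4\ell$. We can therefore choose $T_m\to\infty$ so that $(1-\chi(t/T_m))g_m$, and its derivatives in $t\partial_t$ and $\partial_y$ of order at most $m$, are bounded by $2^{-m}b^{m-1}$. The locally finite sum $g=\sum_m(1-\chi(t/T_m))g_m$ then satisfies

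$$g-\sum_{j<m}g_j\in\mathcal O_m\quad\text{for every }m\ge1. \tag{4.4}$$

In particular $|g|\le1/2$ for large $T_0$. We define the asymptotic motion and its remainder by

$$V_a=\chi(y/2\ell)\,Q(1+g),\qquad v_a=h^{-1/2}V_a,\qquad u_a=\mathcal Tv_a,$$

$$\rho=i\partial_tu_a+\tfrac12\Delta u_a+f(u_a).$$

The function $u_a$ is smooth and is supported in $\big||x|-R\big|\le4\ell w\le R/2$.

**Proposition 4.2.** *(1) In the region $|y|\le2\ell$, $\rho$ and all its derivatives in $(t,x)$ are uniformly negligible. The same holds for $u_a$ in the region $|y|\ge\ell$. In particular $\|\rho\|_2$ is negligible.*

*(2) The estimate (2.10) holds with $u$ replaced by $u_a$. The function $u_a$ is bounded in $H^2$, and*

$$\|u_a\|_\infty\to0,\qquad\|(\Delta+c^2)u_a\|_2\to0. \tag{4.5}$$

*(3) Let $M_0=\sigma_n\|Q\|_2^2$ and $E_0=c^2M_0/2$. Then $M(u_a)\to M_0$, and $E(u_a)-E_0$ is negligible.*

**Proof.** Part (1). For $|y|\le2\ell$ we have $f(V_a)=Q^{p+1}f(1+g)$, and $f$ is smooth on the disc $|z-1|\le1/2$. Taylor's formula, (4.4) and Proposition 4.1 show that the expression (2.7) for $V_a$ lies in $Q\mathcal O_m$ for every $m$. Each derivative in $(t,x)$ costs at most a power of $t$, so the first assertion follows from (2.6). The second follows from $Q\le Ce^{-\ell}$ for $|y|\ge\ell$.

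Part (2). The first assertion follows from $g\in\mathcal O_1$ and the decay of $Q$. Write $u_a=e^{i\varphi}U$ with $U=w^{-2/p}V_a$. Then

$$\|U\|_\infty\le Cw^{-2/p},\qquad\|\nabla^jU\|_2\le Cw^{-j}\quad(j\le2).$$

On the support of $U$ we have $|\nabla\varphi|=\dot R(1+hy)\to c$ uniformly. Also $\Delta\varphi=n\dot R/R\to0$. The remaining assertions follow.

Part (3). We have $M(u_a)=\sigma_n\int|V_a|^2J\,dy\to M_0$. By (4.5), $E(u_a)\to E_0$. Finally $\frac d{dt}E(u_a)=-2\langle\rho,\partial_tu_a\rangle$ is negligible, and we integrate it from infinity. ∎

## 5 The Cauchy problem at infinite initial time

We begin with the linearized equation

$$i\partial_t\varepsilon+\tfrac12\Delta\varepsilon+\mathcal W\varepsilon=0,\qquad\mathcal W=\chi(y/\ell)f'(u_a). \tag{5.1}$$

The potential $\mathcal W$ is smooth and compactly supported in $x$, because $u_a$ does not vanish for $|y|\le2\ell$. Its size is $O(w^{-2})$, and $\|\mathcal W-f'(u_a)\|_\infty$ is negligible. Equation (5.1) defines a real linear propagator $S(t,t')$ on $L^2$, which preserves the Schwartz class.

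By (2.5), $\varepsilon=\mathcal T\widetilde\varepsilon$ solves (5.1) if and only if $\Lambda\widetilde\varepsilon=0$, where

$$\Lambda=\partial_t+iw^{-2}H,\qquad H=K+P,$$

$$K=-\tfrac12h^2\Delta+\tfrac12+(|\xi|-1)^2-W,\qquad W=\chi(y/\ell)f'(V_a),$$

$$P=\omega-\tfrac12-\tfrac12A(|\xi|^2-1)-(|\xi|-1)^2.$$

We have split $H$ so that $K$ is positive away from the shell, while the real function $P$ is small on the shell. Since $|\xi|-1=hy$, $\omega-1/2=O(b)$ and $W$ decays exponentially in $y$, we have

$$|W-f'(Q)|+|PW|\le Cb,\qquad|\partial_tW|\le C/t,\qquad|\nabla P|\le C(1+|\xi|). \tag{5.2}$$

Here and below, time derivatives are taken at fixed $\xi$. We use the norm

$$\|\eta\|_*^2=\|\eta\|_2^2+h^2\|\nabla\eta\|_2^2+\|(|\xi|-1)\eta\|_2^2.$$

**Lemma 5.1.** *Let $\eta$ be a smooth function of $t$ with values in the Schwartz class. Then*

$$\Big|\frac d{dt}\langle\eta,K\eta\rangle-2\langle K\eta,\Lambda\eta\rangle\Big|\le\frac Ct\|\eta\|_*^2.$$

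**Proof.** Since $\langle K\eta,iK\eta\rangle=0$, the expression to be estimated equals

$$\langle\eta,(\partial_tK)\eta\rangle-2w^{-2}\langle K\eta,iP\eta\rangle.$$

The first term is $O(t^{-1})\|\eta\|_*^2$ by (5.2) and $\dot h/h=O(1/t)$. In the second, the real potentials drop out, and

$$\langle K\eta,iP\eta\rangle=\tfrac12h^2\langle\nabla\eta,i\eta\nabla P\rangle-\langle W\eta,iP\eta\rangle=O(b)\|\eta\|_*^2.$$

We conclude by $b/w^2=\tau/t$. ∎

The form $K$ has two almost null directions. We represent them by the two exact symmetries of (1.1) at our disposal, namely phase rotation and time translation. Set

$$\mu=w/\dot R,\qquad\vartheta=\omega/w^2-\dot R^2/2,$$

$$e_1=iv_a,\qquad e_2=-\mu\,\mathcal T^{-1}\big(\partial_tu_a-i\vartheta u_a\big).$$

**Lemma 5.2.** *(1) For $|y|\le2\ell$, the functions $h^{1/2}e_1-iQ$ and $h^{1/2}e_2-Q'$ belong to $Q\mathcal O_1$. The Gram matrix $\langle e_j,e_k\rangle$ has an invertible limit, and*

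$$\|e_j\|_*+\|H(ie_j)\|_2+t\|\partial_te_j\|_2+t\|\partial_tv_a\|_2\le C, \tag{5.3}$$

$$\|Ke_j\|_2+\|He_1\|_2+|\langle e_j,v_a\rangle|\le Cb. \tag{5.4}$$

*(2) We have $\Lambda e_j=\sum_kc_{jk}e_k+r_j$, where the $c_{jk}(t)$ are real and $O(1/t)$, and $\|r_j\|_2+\|Kr_j\|_2$ is negligible.*

**Proof.** Part (1). Differentiating (2.1) and using (2.4) gives

$$e_2=h\big(\xi\cdot\nabla+\tfrac n2\big)v_a-\frac h\tau\,t\partial_tv_a+\frac i2(Ash+b)\,y(2+hy)\,v_a.$$

Since $h\,\xi\cdot\nabla=(1+hy)\partial_y$, the first assertion follows. For $|y|\ge\ell$ the $e_j$ and all their derivatives are negligible. In the variable $y$,

$$K=L-\frac{(n-1)h}{2(1+hy)}\partial_y+h^2y^2+f'(Q)-W.$$

The other assertions now follow from (5.2), from $L(iQ)=LQ'=0$, and from the mutual orthogonality of $Q$, $iQ$ and $Q'$.

Part (2). Apply the operator in (5.1) to $iu_a$ and to $\partial_tu_a$. For $|y|\le\ell$ the results are $i\rho$ and $\partial_t\rho$. For $|y|\ge\ell$ each term is separately negligible, with all its derivatives. Hence, up to remainders of the stated kind,

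$$\Lambda e_1=0,\qquad\Lambda e_2=(\dot\mu/\mu)e_2+\mu\dot\vartheta\,e_1.$$

We have $\dot\mu/\mu=O(1/t)$, because $\mu=ht/\tau$. By (2.4) and (3.5), $\dot\vartheta=O(t^{-1}w^{-2})$. Finally $\mu/w^2=s$ is bounded. ∎

**Lemma 5.3.** *There are $c_1,C_1>0$ such that for large $t$ and all radial $\eta\in\Sigma$ orthogonal to $e_1$ and $e_2$,*

$$\langle\eta,K\eta\rangle+C_1\langle\eta,v_a\rangle^2\ge c_1\|\eta\|_*^2.$$

**Proof.** Take smooth real functions $\chi_1,\chi_2$ of $y/\ell$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $|y|\le2\ell$ and $\chi_1=0$ for $|y|\ge4\ell$. Then

$$\langle\eta,K\eta\rangle=\sum_j\langle\chi_j\eta,K\chi_j\eta\rangle+O(\ell^{-2})\|\eta\|_2^2,$$

and the same formula holds for $\|\cdot\|_*^2$. Since $W\chi_2=0$, the term $j=2$ is at least $\frac12\|\chi_2\eta\|_*^2$.

For $j=1$ put $\psi(y)=(\sigma_nh)^{1/2}(\chi_1\eta)(1+hy)$. On the support of $\psi$, the weight $J$ tends to $1$ and $hy$ tends to $0$, uniformly. By (5.2),

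$$\langle\chi_1\eta,K\chi_1\eta\rangle=\langle\psi,L\psi\rangle+o(1)\|\psi\|_{H^1}^2,\qquad\|\chi_1\eta\|_*^2=(1+o(1))\|\psi\|_{H^1}^2.$$

By Lemma 5.2, the scalar products of $\eta$ with $v_a,e_1,e_2$ equal $\sigma_n^{1/2}$ times those of $\psi$ with $Q,iQ,Q'$, up to $o(1)\|\eta\|_2$. The result follows from (3.3). ∎

We can now estimate the linearized evolution.

**Proposition 5.1.** *There are $\nu,C>0$ such that, for large $T_0$, all $t,t'\ge T_0$ and all radial $\varepsilon_0\in L^2$,*

$$\|S(t,t')\varepsilon_0\|_2\le C\max(t,t')^\nu\,\|\varepsilon_0\|_2. \tag{5.5}$$

**Proof.** We first prove the same bound in $\Sigma$. Let $\widetilde\varepsilon$ be a radial Schwartz solution of $\Lambda\widetilde\varepsilon=0$. Decompose it as

$$\widetilde\varepsilon=a_1e_1+a_2e_2+\eta,\qquad a_j\in\mathbb R,\qquad\langle\eta,e_j\rangle=0.$$

By Lemma 5.2, part (2),

$$\Lambda\eta=-\sum_kd_ke_k-\sum_ja_jr_j,\qquad d_k=\dot a_k+\sum_ja_jc_{jk}. \tag{5.6}$$

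In this proof $\delta(t)$ denotes negligible functions that do not depend on the solution. Differentiating the orthogonality relations gives

$$0=\langle\Lambda\eta,e_j\rangle+w^{-2}\langle\eta,H(ie_j)\rangle+\langle\eta,\partial_te_j\rangle.$$

By (5.3) and the invertibility of the Gram matrix,

$$|d|\le Cw^{-2}\|\eta\|_2+\delta|a|. \tag{5.7}$$

Let $m=\langle\eta,v_a\rangle$ and

$$Y=\langle\eta,K\eta\rangle+C_1m^2+b^2|a|^2.$$

By Lemma 5.3, $Y$ is comparable to $\|\eta\|_*^2+b^2|a|^2$. We estimate the derivatives of its three terms, using $b/w^2\le C/t$ each time.

First, by (5.4), (5.6) and (5.7),

$$|\langle K\eta,\Lambda\eta\rangle|\le C\big(b|d|+\delta|a|\big)\|\eta\|_2\le CY/t.$$

Lemma 5.1 then bounds the derivative of $\langle\eta,K\eta\rangle$ by $CY/t$.

Next,

$$\dot m=\langle\Lambda\eta,v_a\rangle+w^{-2}\langle\eta,He_1\rangle+\langle\eta,\partial_tv_a\rangle,$$

so that $|\dot m|\le CY^{1/2}/t$ by (5.3), (5.4) and (5.7).

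Finally, by (3.5), (5.6) and (5.7),

$$\Big|\frac d{dt}(ba)\Big|\le b|d|+Cb|a|/t\le CY^{1/2}/t.$$

Altogether $|\dot Y|\le CY/t$. Therefore $Y(t)\le\max(t,t')^CY(t')$ for $t,t'\ge T_0$, in either order. The quantities $Y^{1/2}$, $\|\widetilde\varepsilon\|_*$ and $\|\mathcal T\widetilde\varepsilon\|_\Sigma$ are equivalent up to fixed powers of $t$. By density we obtain (5.5) with $\Sigma$ in place of $L^2$.

Since $\mathcal W$ is symmetric, (5.1) preserves the form $\langle i\varepsilon_1,\varepsilon_2\rangle$. Hence

$$\langle iS(t,t')\varepsilon_1,\varepsilon_2\rangle=\langle i\varepsilon_1,S(t',t)\varepsilon_2\rangle,$$

and the same bound holds in the dual space $\Sigma'$. The radial parts of $\Sigma$, $L^2$ and $\Sigma'$ belong to the Hilbert scale of the operator $1-\Delta+|x|^2$. Interpolation, applied to the complexification of $S(t,t')$, gives (5.5). ∎

The remainder $\rho$ decays faster than any power, so the loss in (5.5) is harmless.

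**Proposition 5.2.** *There exists a radial solution $u\in\mathcal C(\mathbb R,\Sigma)$ of (1.1) such that $\|u(t)-u_a(t)\|_\Sigma$ is negligible. It has mass $M_0$ and energy $E_0$.*

**Proof.** *Step 1. Construction in $L^2$.* The function $u=u_a+\varepsilon$ solves (1.1) if and only if

$$i\partial_t\varepsilon+\tfrac12\Delta\varepsilon+\mathcal W\varepsilon=G(\varepsilon):=-\rho-\big(f'(u_a)-\mathcal W\big)\varepsilon-N(\varepsilon), \tag{5.8}$$

where $N(\varepsilon)=f(u_a+\varepsilon)-f(u_a)-f'(u_a)\varepsilon$. With $e=|\varepsilon_1|+|\varepsilon_2|$ we have

$$|N(\varepsilon_1)-N(\varepsilon_2)|\le C\big(e^p+|u_a|^{p-1}e\big)|\varepsilon_1-\varepsilon_2|,$$

and the second term in the bracket is absent if $p\le1$.

Let $\sigma=\min(p,1)$. We use Hölder's inequality, the fact that $q>p+2$, and the boundedness of $u_a$ in $L^r$. For $\varepsilon_1,\varepsilon_2$ in the unit ball of $X_j$ we obtain

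$$\|G(\varepsilon_1)-G(\varepsilon_2)\|_{X_j'}\le C\big(\delta_j+\|\varepsilon_1\|_{X_j}^\sigma+\|\varepsilon_2\|_{X_j}^\sigma\big)\|\varepsilon_1-\varepsilon_2\|_{X_j}. \tag{5.9}$$

Also $\|G(0)\|_{X_j'}\le\delta_j$. Here $\delta_j$ decays faster than any power of $j$.

Since $\|\mathcal W\|_\infty\to0$, Lemma 3.1, part (1) remains valid for the operator in (5.1) when $j$ is large. For a given source $G$, solve the linear equation with source $1_{I_m}G$ and with zero value for $t\ge m+1$. Let $\mathcal GG$ be the sum of these solutions over $m$. By Proposition 5.1,

$$\|\mathcal GG\|_{X_j}\le C\sum_{m\ge j}m^\nu\|G\|_{X_m'}. \tag{5.10}$$

Fix $k$ with $k\sigma\ge\nu+2$, and a large integer $j_0$. Consider the unit ball for the norm $\sup_{j\ge j_0}j^k\|\varepsilon\|_{X_j}$. For an integer $T>j_0$, or for $T=\infty$, define

$$\Gamma_T\varepsilon=\mathcal G\big(1_{t\le T}\,G(\varepsilon)\big).$$

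By (5.9) and (5.10), both the norm of $\Gamma_T0$ and the Lipschitz constant of $\Gamma_T$ on the ball are $O(1/j_0)$, uniformly in $T$. Hence $\Gamma_T$ has a fixed point $\varepsilon_T$ in the ball. We write $\varepsilon=\varepsilon_\infty$.

The same estimates show that $(\Gamma_\infty-\Gamma_T)\varepsilon$ has norm $O(1/T)$. Therefore $\varepsilon_T\to\varepsilon$. They also show that a bound $\|\varepsilon\|_{X_j}=O(j^{-k'})$ with $k'\ge k$ improves to $O(j^{-k'-1})$. Thus $\|\varepsilon(t)\|_2$ is negligible. By Lemma 3.1, $u=u_a+\varepsilon$ extends to a global solution, and its mass is $M_0$.

*Step 2. The energy.* For finite $T$, the function $u_T=u_a+\varepsilon_T$ solves (1.1) on $[j_0,T]$, with $u_T(T)=u_a(T)$. By Lemma 3.1 it is an $H^1$ solution with energy $E(u_a(T))$, and it is bounded in $H^1$ uniformly in $T$. Hence $u_T(j_0)\to u(j_0)$ weakly in $H^1$ and strongly in $L^r$. It follows that $u\in\mathcal C(\mathbb R,H^1)$ and $E(u)\le E_0$.

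Now $\varepsilon$ is bounded in $H^1$, so $\|\varepsilon\|_r$ is negligible by interpolation. We have the identity

$$\tfrac12\|\nabla\varepsilon\|_2^2=E(u)-E(u_a)+\langle\Delta u_a,\varepsilon\rangle+\tfrac2r\big(\|u\|_r^r-\|u_a\|_r^r\big).$$

By Proposition 4.2, its right hand side is $E(u)-E_0$ plus a negligible term. Therefore $E(u)=E_0$, and $\|\nabla\varepsilon\|_2$ is negligible.

*Step 3. The variance.* Let $\varrho=\min(|x|,\lambda)$ with $\lambda>0$. The equation for $\varepsilon$ gives

$$\Big|\frac d{dt}\|\varrho\varepsilon\|_2^2\Big|\le2\|\varrho\varepsilon\|_2\|\nabla\varepsilon\|_2+2\big|\big\langle\varrho^2\varepsilon,\,i\big(f(u)-f(u_a)+\rho\big)\big\rangle\big|.$$

The integrand of the last term vanishes outside the support of $u_a$, because $\varepsilon=u$ there. That term is thus bounded by $CR^2(\|\varepsilon\|_r+\|\varepsilon\|_2)$, which is negligible uniformly in $\lambda$.

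For fixed $\lambda$, $\|\varrho\varepsilon\|_2$ tends to zero as $t\to\infty$. Integrating from infinity, we find that $Z(t)=\sup_{t'\ge t}\|\varrho\varepsilon(t')\|_2$ satisfies $Z^2\le\delta Z+\delta$, with $\delta$ negligible and independent of $\lambda$. Letting $\lambda\to\infty$ shows that $\|x\varepsilon\|_2$ is negligible. By Lemma 3.1, $u\in\mathcal C(\mathbb R,\Sigma)$. ∎

**Proof of Proposition 2.1.** The result follows from Proposition 5.2, Proposition 4.2, part (2), and Lemma 3.3. ∎

**Proof of Proposition 2.2.** Part (1). We may replace $u$ by $u_a$, which is bounded in $L^2$.

Let $z$ be localized. By precompactness, $|z(t)|$ is the sum of a function bounded in $L^1$ and a function as small as we wish in $L^2$, uniformly in $t$. Since $\|u_a\|_\infty\to0$, we obtain $\int|u_a||z|\,dx\to0$.

Let $z$ be radiative. For $\epsilon>0$ let

$$B_\epsilon=\{k\in\mathbb R^n:\big||k|^2-c^2\big|<\epsilon\}.$$

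The measure of $B_\epsilon$ tends to zero with $\epsilon$. By (4.5), the $L^2$ norm of $\widehat u_a(t)$ outside $B_\epsilon$ tends to zero as $t\to\infty$. Since $R/t\to c$ and $\ell w/t\to0$, the support of $u_a(t)$ lies in $tB_\epsilon$ for large $t$. By the Schwarz inequality,

$$\limsup_{t\to\infty}\Big|\int u_a\overline z\,dx\Big|\le M_0^{1/2}\min\Big(\sup_t\|\widehat z(t)\|_{L^2(B_\epsilon)},\ \sup_t\|z(t)\|_{L^2(tB_\epsilon)}\Big).$$

The right hand side tends to zero with $\epsilon$.

Suppose now that $u(t)$ were a finite sum of localized and radiative families, up to $o(1)$ in $L^2$. Taking the scalar product with $u(t)$ would give $M_0=0$, which is false.

Part (2). For $\lambda>0$, the solution $\lambda^{2/p}u(\lambda^2t,\lambda x)$ also has the property of Part (1). Its mass is $\lambda^{4/p-n}M_0$, and its energy is $(\lambda c)^2/2$ times its mass. Since $4/p>n$, the mass takes every positive value, and the $H^1$ norm tends to zero with $\lambda$, uniformly in time. Taking $c=0$ gives the first assertion. For $p<4/(2n-1)$, varying $c>0$ gives the second. ∎
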